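# Analysis of diffusion with a large critical drift and of a taxis cascade modeling foraging

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $\partial_t\varphi=\Delta\varphi+b\cdot\nabla\varphi$ with a drift in the critical space $L^\infty_tL^n_x$, $n\ge2$. We prove a Hölder estimate and a Harnack inequality whose constants depend only on the norm of $b$. No smallness, continuity in time or condition on $\nabla\cdot b$ is imposed. We then consider the forager–exploiter model on a two-dimensional torus. When the resource diffuses faster than the foragers, we prove that classical solutions are global, whatever the size of the data and of the taxis coefficients.

**Math. Subject Classification.** 35B65, 35K10, 35K55, 60J60, 92C17.

## 1. Introduction

Animals that feed in groups do not all search in the same way. Some of them detect the food and move towards it, while others simply follow the first ones. Tania, Vanderlei, Heath and Edelstein-Keshet [16] described this behavior by the system

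$$
\left\{\begin{aligned}
&\partial_tu-\Delta u+\chi\nabla\cdot(u\nabla w)=0,\\
&\partial_tv-D\Delta v+\xi\nabla\cdot(v\nabla u)=0,\\
&\partial_tw-d\Delta w=-\beta(u+v)w-\gamma w+g.
\end{aligned}\right.\tag{FE}
$$

The unknowns are

- the density $u$ of foragers, whose diffusivity is normalized to $1$,
- the density $v$ of exploiters, which follow the foragers,
- the concentration $w$ of the resource, which is supplied at the rate $g$.

In one dimension, classical solutions are global [17]. In higher dimensions, global solvability has been obtained under smallness assumptions or with superlinear damping [4, 18, 19]; see [5] for a recent account. Chemotaxis–consumption with a single population is now understood in all dimensions [15]. No energy structure is known for the cascade, and the problem with large data has remained open even in the plane.

A related setting appears in the analysis of ant foraging by Alonso, Amorim and Goudon [1]. In their system the attractant is emitted by a second, diffusing population, and they show that this detour prevents blow-up in the plane. They estimate the unknowns one after another around the loop, starting from the conserved mass. Two devices are used. The drift is turned into a source term by Young's inequality. The Duhamel integral is cut at a free time, and its older part is controlled by the mass.

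Our analysis of (FE) has a similar structure, with the foragers as the intermediate population. There is one important difference. In [1] each stage gains regularity, so that the drifts end up bounded. For (FE), the cut only gives a drift with critical scaling and arbitrary size. This raises a question about the linear equation

$$
\partial_t\varphi=\Delta\varphi+b\cdot\nabla\varphi,\tag{DD}
$$

which is of independent interest: *do the Hölder and Harnack estimates hold for $b\in L^\infty_tL^n_x$ of any size?*

This is the endpoint of the Ladyzhenskaya–Prodi–Serrin scale $L^q_tL^p_x$, $n/p+2/q=1$. For $q<\infty$, the time interval splits into finitely many pieces on which the norm is small, and the classical theory [8] applies. For $q=\infty$ this splitting is useless. The estimates are known if $\nabla\cdot b$ vanishes or has a favorable sign [11, 14]. They are also known for time-independent drifts in $L^n$ [6, 13]. Krylov's time-dependent theory [6] requires $\sup_t|b|\in L^n$ at this endpoint. The results on the associated stochastic equation [3, 12] use smallness, continuity in time with values in $L^n$, or a condition on the divergence. To our knowledge the general case was open. The obstacle is that a small trap, moving very fast, might carry a particle across the whole domain.

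We answer the question positively. The argument is organized around a growth lemma, as in Krylov–Safonov [7]. It uses Moser's logarithmic estimate [10], and slices a ball into many shells, as is done for time-independent drifts [6, 13]. The new point is that the best constant in the growth lemma improves itself. A particle has many successive opportunities to leave a trap, and their number outweighs the cost of each one.

The paper is organized as follows. Section 2 contains the hypotheses and the statements. Section 3 treats (DD). Section 4 applies the result to (FE), first to the foragers and then to the exploiters. An entropy inequality is recalled in the Appendix.

## 2. Notations, hypotheses and main results

We write $K(t,x)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$, $S_t$ for the heat semigroup, and $Q_\rho=[-\rho^2,0]\times\overline B_\rho$. The mean of a function over a set $A$ is denoted by $\langle\cdot\rangle_A$.

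A drift $b:\mathbb R\times\mathbb R^n\to\mathbb R^n$ is *regular* if it is bounded, Hölder continuous, and Lipschitz in $x$. This assumption is only qualitative: no constant will depend on it. We denote by $\mathbb P_{t,x}$ the law of the diffusion
$$dX_s=b(s,X_s)\,ds+\sqrt2\,dB_s,\qquad X_t=x,$$
and by $\mathbb P^0_{t,x}$ the same law for $b=0$.

**Main hypotheses.** We assume one of the following.

**(H1)** $n\ge2$ and $\sup_t\|b(t)\|_{L^n(\mathbb R^n)}\le E$.

**(H2)** $n=2$ and, for every interval $I$ with $|I|\le1$ and every ball $B$ of radius $2$, one can write $b=b'+b''$ on $I\times B$ with
$$\|b'\|_{L^4(I\times B)}\le E,\qquad \|b''\|_{L^2(I\times B)}\le E|I|^{1/2}.$$

For $n=2$, (H1) implies (H2). Both hypotheses are preserved by translations, by time reversal, and by the dilations $b\mapsto\rho\, b(\rho^2t,\rho x)$ with $\rho\le1$.

**Theorem 2.1.** *Let $b$ be regular and satisfy (H1) or (H2). There exist $\alpha,c,C>0$, depending only on $n$ and $E$, with the following properties.*

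*(i) Hölder estimate. Every classical solution of (DD) in $Q_1$ satisfies*
$$\operatorname{osc}_{Q_\rho}\varphi\le C\rho^\alpha\operatorname{osc}_{Q_1}\varphi,\qquad 0<\rho\le1.$$

*(ii) Harnack inequality. Every nonnegative classical solution in $[-1,1]\times\overline B_3$ satisfies*
$$\varphi(0,0)\le C\varphi(1,y),\qquad |y|\le1.$$

*(iii) Gaussian tails. For $0<s\le1$ and $L>0$,*
$$\mathbb P_{t,x}\Big(\sup_{t\le t'\le t+s^2}|X_{t'}-x|\ge Ls\Big)\le Ce^{-cL^2}.$$

**Theorem 2.2.** *Let $\mathbb T$ be a flat two-dimensional torus. Let $d>1$, $D>0$, $\chi,\xi\in\mathbb R$ and $\beta,\gamma\ge0$, and let $g\ge0$ be bounded and of class $C^1$. For all nonnegative $u_0,v_0,w_0\in W^{1,\infty}(\mathbb T)$, the classical solution of (FE) is global. If $\gamma>0$ or $g=0$, it is bounded on $[0,\infty)\times\mathbb T$.*

**Remark 2.3.** Let $b$ be merely measurable and satisfy (H1). Mollify $b$ and solve the Cauchy problem with a bounded datum. The solutions are uniformly bounded. They are equicontinuous for $t>0$ by (i), and their gradients are bounded in $L^2_{\rm loc}$ by the energy inequality. A subsequence therefore converges to a Hölder continuous weak solution which satisfies (i) and (ii). We do not claim uniqueness for such rough drifts.

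The space $L^n$ cannot be replaced by weak $L^n$. Indeed, $\varphi=|x|^2$ solves (DD) with $b=-nx/|x|^2$ and violates the Harnack inequality.

**Remark 2.4.** By even reflection, Theorem 2.2 also covers rectangles with no-flux conditions, for instance when $g$ is constant. It does not cover curved boundaries, nor the range $d\le1$, which contains the frequent normalization $d=1$. These cases remain open. The assumption $d>1$ is used in Lemma 4.3 and in its consequences.

## 3. Analysis of the equation (DD)

In this section, constants depend only on $n$ and $E$ unless otherwise indicated. Theorem 2.1 follows from the next statement.

**Proposition 3.1.** *There is $q_0>0$ such that, for all $(t,x)$, all $0<\rho\le1$ and all Borel sets $\Gamma\subset B_\rho(x)$ with $|\Gamma|\ge4^{-n}|B_\rho|$,*
$$
\mathbb P_{t,x}\big(X_{t+\rho^2}\in\Gamma,\ \ X_s\in B_{2\rho}(x)\text{ for }t\le s\le t+\rho^2\big)\ge q_0.\tag{3.1}
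$$

### 3.1. From the drift to a source term

For the given drift, let $q$ be the infimum of the left side of (3.1) over all admissible $t,x,\rho,\Gamma$. Fix one admissible choice. After a translation and a dilation, we have $t=0$, $x=0$, $\rho=1$. All the probabilities in (3.1) for the new drift are still at least $q$. Set
$$
\sigma(s,y)=\mathbb P_{s,y}\big(X_1\in\Gamma,\ X\in B_2\text{ on }[s,1]\big),\qquad \ell=\log(1/\sigma)\ge0.
$$
The function $\sigma$ is a positive classical solution of $\partial_s\sigma+\Delta\sigma+b\cdot\nabla\sigma=0$ in $[0,1)\times B_2$. Our aim is to bound $\sigma(0,0)$ from below.

For $0\le s\le\frac12$ and $|y|\le\frac32$, the event defining $\sigma$ has $\mathbb P^0_{s,y}$-probability at least $c(n)>0$. For such $(s,y)$, Lemma A.1 gives
$$
\ell(s,y)\le C+C\int_s^1\!\!\int_{B_2}K(s'-s,y-z)\,|b(s',z)|^2\,dz\,ds'.\tag{3.2}
$$
Since $b$ is bounded, and the dilation does not increase its supremum, (3.2) shows that $q>0$. This lower bound depends on $\|b\|_\infty$, and only its positivity will be used.

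The right side of (3.2) is not controlled pointwise by $E$, so we average it. A *chain of step* $r\le\frac18$ is a family of points $(T_i,y_i)$, $0\le i<N$, with $0\le T_i\le\frac14$ and $|y_i|\le1$. Its *cost* is
$$
\mathcal C=\frac1N\sum_i\big\langle\ell(T_i+r^2,\cdot)\big\rangle_{B_r(y_i)}.
$$
Since $\mathbf 1_{B_r}/|B_r|\le CK(r^2,\cdot)$, the estimate (3.2) yields
$$
\mathcal C\le C+C\int_0^1\!\!\int_{B_2}\nu\,|b|^2,\qquad
\nu(s,z)=\frac1N\sum_{i:\,T_i+r^2\le s}K(s-T_i,y_i-z).\tag{3.3}
$$

**Lemma 3.2 (fast chains).** *Let $N=\lfloor1/(4r)\rfloor$, $|y_i|=4ir$ and $0\le T_i\le r^2$. Then $\mathcal C\le C_0$, where $C_0$ does not depend on $r$.*

*Proof.* In each term of $\nu$ we have $s\ge r^2$ and $s/2\le s-T_i\le s$. Moreover $|y_i-z|\ge|4ir-|z||$. Hence $\|\nu(s)\|_1\le1$ and
$$
\|\nu(s)\|_\infty\le\frac{Cs^{-n/2}}N\sum_ie^{-(4ir-|z|)^2/4s}\le Cs^{(1-n)/2},
$$
where the middle sum is understood as its supremum over $z$. Under (H1), Hölder's inequality gives
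$$\int\nu|b|^2\,dz\le E^2\|\nu(s)\|_\infty^{2/n}\le Cs^{-1+1/n},$$
which is integrable on $(0,1)$. Under (H2), for $I=[\tau,2\tau]$,
$$
\iint_{I\times B_2}\nu|b|^2\le2E^2\|\nu\|_{L^2(I\times\mathbb R^2)}+2E^2\tau\|\nu\|_{L^\infty(I\times\mathbb R^2)}\le C\tau^{1/4}.
$$
We conclude by summing over dyadic $\tau$. ∎

**Lemma 3.3 (slow chains).** *Let $\delta\le\frac1{64}$, $r^2\le\delta$ and $N=\lfloor\delta/r^2\rfloor$. There is $T_0\in[0,r^2)$ such that, with $T_i=T_0+ir^2$ and for every choice of the points $y_i\in\overline B_1$,*
$$
\mathcal C\le C_\delta\big(\log(1/r)\big)^{\zeta},\qquad \zeta=\max\{\tfrac12,1-\tfrac2n\}<1 .
$$

*Proof.* Note that $Nr^2\ge\delta/2$.

*The case $n=2$.* We have $\partial_s\ell=|\nabla\ell|^2-\Delta\ell-b\cdot\nabla\ell$. Let $\eta$ be a cutoff supported in $B_{3/2}$ and equal to $1$ on $B_{5/4}$. Young's inequality gives
$$
\frac{d}{ds}\int\eta^2\ell\ge\frac12\int\eta^2|\nabla\ell|^2-C-\int\eta^2|b|^2 .
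$$
By (H2), $\int_0^1\!\int_{B_2}|b|^2\le C$. By (3.2), it follows that $\int_{B_{3/2}}\ell(s)\le C$ for $s\le\frac12$. Since $\ell\ge0$, we obtain
$$\int_0^{1/2}\|\nabla\ell(s)\|^2_{L^2(B_{5/4})}\,ds\le C.$$
Averaging over $T_0$, we find a value for which
$$\frac1N\sum_i\|\nabla\ell(T_i+r^2)\|^2_{L^2(B_{5/4})}\le C/\delta.$$
Finally, for $|y|\le1$,
$$
\langle\ell\rangle_{B_r(y)}\le\langle\ell\rangle_{B_{1/4}(y)}+C\int_{B_{1/4}(y)}\frac{|\nabla\ell|}{r+|z-y|}\,dz\le C+C\sqrt{\log(1/r)}\,\|\nabla\ell\|_{L^2(B_{5/4})}.
$$
Averaging over $i$ proves the claim.

*The case $n\ge3$.* Take $T_0=0$. Fix $s$ and set $F=|b(s)|^2$ and $F^{**}(m)=m^{-1}\sup_{|A|=m}\int_AF$. Group the terms of $\nu(s)$ according to
$$4^{-j-1}<s-T_i\le4^{-j},\qquad 0\le j\le J:=\lfloor\log_2(1/r)\rfloor.$$
The group $j$ contains at most $2\cdot4^{-j}/r^2$ kernels. Each of them has integral $1$ and is bounded by $C2^{jn}$, so its integral against $F$ is at most $CF^{**}(2^{-jn})$. Therefore
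$$
\int\nu F\,dz\le\frac C\delta\sum_{j=0}^J4^{-j}F^{**}(2^{-jn})\le\frac C\delta J^{1-2/n}\Big(\sum_j2^{-jn}F^{**}(2^{-jn})^{n/2}\Big)^{2/n}.
$$
Since $n/2>1$, Hardy's inequality bounds the last factor by $C\|F\|_{n/2}\le CE^2$. We conclude with (3.3). ∎

### 3.2. From bounds in measure to a pointwise bound

*Proof of Proposition 3.1.* Given $r$ and $\lambda$, call $(T,y)$ *favorable* if $\sigma(T+r^2,\cdot)\ge\lambda$ on at least half of $B_r(y)$. We use three observations.

**(a)** If a chain has cost at most $\Lambda$, then at least half of its points are favorable for $\lambda=e^{-4\Lambda}$. This is Markov's inequality, applied twice.

**(b)** Start the diffusion from a favorable point $(T,y)$. By the definition of $q$, with probability at least $q$ it stays in $B_{2r}(y)$ until the time $T+r^2$ and then satisfies $\sigma(T+r^2,X_{T+r^2})\ge\lambda$. We call this event a *success*.

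**(c)** Let $\tau$ be the first time at which $\sigma(s,X_s)\ge\lambda$. Let $\mathcal H$ be the event that $\tau\le\frac12$ and $X$ stays in $B_2$ up to $\tau$. With $\mathbb P=\mathbb P_{0,0}$, the strong Markov property gives $\sigma(0,0)\ge\lambda\,\mathbb P(\mathcal H)$.

Put $\lambda_1=e^{-4C_0}$. Choose $r_1\le\frac18$ so small that $N_1=\lfloor1/(4r_1)\rfloor$ satisfies $\lambda_1N_1\ge16$, and set $\delta=r_1^2$.

Next, for $r_2\le r_1$, put $N_2=\lfloor\delta/r_2^2\rfloor$ and $\lambda_2=\exp\big(-4C_\delta(\log1/r_2)^\zeta\big)$. Since $\zeta<1$, we can choose $r_2$ so small that $\lambda_2N_2\ge16$. All these numbers depend only on $n$ and $E$.

Let $\mathcal G$ be the event that $|X|<1$ on $[0,\delta]$. We distinguish two cases.

*Fast case: $\mathbb P(\mathcal G)\le\frac12$.* Take $r=r_1$, $\lambda=\lambda_1$ and $N=N_1$. Let $T_i$ be the first time at which $|X|=4ir$. Let $\mathcal E_i$ be the event that $T_i\le r^2$, that $(T_i,X_{T_i})$ is favorable, and that it is followed by a success.

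On $\mathcal E_i$ we have $|X|<4ir+2r$ up to the time $T_i+r^2$, so $T_j>r^2$ for all $j>i$. The events $\mathcal E_i$ are thus disjoint, and they are contained in $\mathcal H$.

Outside $\mathcal G$, all the $T_i$ are at most $r^2$, and the points $(T_i,X_{T_i})$ form a fast chain. By Lemma 3.2 and (a), at least $N/2$ of them are favorable. Using (b) at the stopping times $T_i$, we get
$$
\mathbb P(\mathcal H)\ge q\sum_i\mathbb P\big(T_i\le r^2,\ (T_i,X_{T_i})\text{ favorable}\big)\ge\frac{qN}4 .
$$
By (c), $\sigma(0,0)\ge\lambda_1N_1q/4\ge2q$.

*Slow case: $\mathbb P(\mathcal G)>\frac12$.* Take $r=r_2$, $\lambda=\lambda_2$ and $N=N_2$. If $\mathbb P(\mathcal G,\ \tau\le\delta)\ge\frac14$, then $\sigma(0,0)\ge\lambda_2/4$ by (c).

Otherwise $\mathbb P(\mathcal G,\ \tau>\delta)\ge\frac14$. Let $T_i<\delta$ be the deterministic times of Lemma 3.3. Let $\mathcal E_i$ be the event that $|X|<1$ on $[0,T_i]$, that $\tau>T_i$, and that $(T_i,X_{T_i})$ is favorable and followed by a success.

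On $\mathcal E_i$ we have $T_i<\tau\le T_i+r^2$. These events are again disjoint and contained in $\mathcal H$. On $\mathcal G$, Lemma 3.3 and (a) provide at least $N/2$ favorable points. Hence
$$
\mathbb P(\mathcal H)\ge q\sum_i\mathbb P\big(\mathcal G,\ \tau>\delta,\ (T_i,X_{T_i})\text{ favorable}\big)\ge\frac{qN}8 ,
$$
and $\sigma(0,0)\ge\lambda_2N_2q/8\ge2q$.

In all cases $\sigma(0,0)\ge\min\{2q,\lambda_2/4\}$. Taking the infimum over the admissible choices gives $q\ge\min\{2q,\lambda_2/4\}$. Since $q>0$, we conclude that $q\ge\lambda_2/4=:q_0$. ∎

### 3.3. Hölder estimate, Harnack inequality and tails

*Proof of Theorem 2.1.* The remaining steps are classical [7]. Apply Proposition 3.1 to the time-reversed drift and use Itô's formula. We obtain the following property, for $\rho\le1$.

**(G)** If $\varphi\ge0$ solves (DD) in $[t-\rho^2,t]\times \overline B_{2\rho}(x)$, and $\varphi(t-\rho^2,\cdot)\ge1$ on a fraction $4^{-n}$ of $B_\rho(x)$, then $\varphi(t,x)\ge q_0$.

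(i) Let $0\le\varphi\le1$ in $Q_{3\rho}$. One of the functions $\varphi$ and $1-\varphi$ is at least $\frac12$ on half of $B_{\rho/2}$ at the time $-\rho^2$. Apply (G) at $(t,x)\in Q_{\rho/4}$, with the radius $(\rho^2+t)^{1/2}$. This function is then at least $q_0/2$ on $Q_{\rho/4}$. Thus $\operatorname{osc}_{Q_{\rho/4}}\varphi\le(1-q_0/2)\operatorname{osc}_{Q_{3\rho}}\varphi$, and we iterate.

(ii) Suppose that $\varphi(s,\cdot)\ge1$ on $B_r(z)$, where $-1\le s\le0$, $|z|\le1$ and $r\le\frac1{50}$. By (G), $\varphi(s+\rho^2,\cdot)\ge q_0$ on $B_{2r}(z)$ for every $\rho\in[3r,4r]$.

Double the radius in this way until it reaches a value $r'\in(\frac1{100},\frac1{50}]$. This takes a time less than $\frac1{100}$. Then reach the time $1$ in $N\le C$ equal steps with $\rho\in[3r',4r']$, moving the center by at most $r'$ at each step. Since $Nr'>2$, we obtain
$$
\varphi(1,y)\ge c\,r^{p}\quad\text{for }|y|\le1,\qquad p=\log_2(1/q_0).\tag{3.4}
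$$

Now assume $\varphi(0,0)>0$, and let $\varrho\in[0,1)$ maximize $(1-\varrho)^p\max_{Q_\varrho}\varphi$. Let $H=\varphi(s,z)$ be the maximum of $\varphi$ on $Q_\varrho$, and put $r=(1-\varrho)/2$. Then $H(2r)^p\ge\varphi(0,0)$, and $\varphi\le2^pH$ on $(s,z)+Q_r$. By (i), $\varphi(s,\cdot)\ge H/2$ on $B_{\varepsilon r}(z)$ for some $\varepsilon=\varepsilon(n,E)\le\frac1{50}$. Hence (3.4) gives $\varphi(1,y)\ge cHr^p\ge c'\varphi(0,0)$.

(iii) Let $\vartheta$ be the time needed to move a distance $2r$, with $r\le1$. By (3.1), $\mathbb E\,e^{-\vartheta/r^2}\le1-q_0/2$ from any starting point. Moving a distance $Ls$ requires at least $\lfloor Ls/2r\rfloor$ successive such moves. The probability in (iii) is therefore at most
$$e^{s^2/r^2}(1-q_0/2)^{\lfloor Ls/2r\rfloor}.$$
For $L\ge8/q_0$, the choice $r=8s/(q_0L)$ gives the bound $2e^{-q_0^2L^2/64}$. Smaller values of $L$ are absorbed in $C$. ∎

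## 4. Analysis of the model (FE)

From now on $n=2$. Functions on $\mathbb T$ are identified with periodic functions on $\mathbb R^2$.

### 4.1. From $L^1$ to Morrey regularity

The exponent in Theorem 2.1 may be very small. We recover a large exponent when the energy of the drift is summable over the scales at a point, that is, when for some $\kappa>0$
$$
\int_0^1\!\!\int K(\kappa\tau,x_0-y)\,|b(t_0-\tau,y)|^2\,dy\,d\tau\le E.\tag{H+}
$$

**Proposition 4.1.** *Let $b$ be regular and satisfy (H2) and (H+). Let $z\ge0$ be a bounded classical solution of $\partial_tz-\Delta z+\nabla\cdot(zb)=0$. Then, for $0<\rho\le s\le1$,*
$$
\int_{B_\rho(x_0)}z(t_0,\cdot)\le C\Big(\frac\rho s\Big)^{3/2}\int z(t_0-s^2,y)\,e^{-|y-x_0|/s}\,dy,\tag{4.1}
$$
*where $C$ depends only on $E$ and $\kappa$.*

*Proof.* Take $(t_0,x_0)=(0,0)$. Let $\theta\le\frac18$, to be fixed below, and let $s_k=\theta^ks$. Define
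$$
\psi(t,y)=\mathbb P_{t,y}(X_0\in B_\rho),\qquad m_k=\sup_ye^{|y|/s_k}\psi(-s_k^2,y).
$$
By duality, it suffices to prove that $m_0\le C(\rho/s)^{3/2}$.

By Theorem 2.1(iii), there is $C_1\ge1$ such that $\mathbb E_{t,y}\,e^{8|X_{t'}-y|/s'}\le C_1$ whenever $0\le t'-t\le s'^2\le1$. In particular $m_{k_0}\le eC_1$, where $k_0$ is the last index with $s_{k_0}\ge\rho$. Set
$$
\phi_k(y)=\mathbb E_{-s_k^2,y}\exp\big(-|X_{-s_{k+1}^2}|/s_{k+1}\big).
$$
Then $\phi_k\le1$, $\phi_k(y)\le C_1e^{-8|y|/s_k}$ and $\psi(-s_k^2,\cdot)\le m_{k+1}\phi_k$. Consequently
$$
m_k\le C_1^{1/8}(\sup\phi_k)^{7/8}\,m_{k+1}.\tag{4.2}
$$

For $b=0$ one has $\phi_k\le C_2\theta^2$ with an absolute constant $C_2$. Fix $\theta$ such that $C_1^{1/8}(4C_2\theta^2)^{7/8}\le\theta^{3/2}$. Call $k$ *good* if $\sup\phi_k\le4C_2\theta^2$. In view of (4.2), it remains to bound the number of indices which are not good.

Rescale so that $s_k=1$. There is $L$ such that $\phi_k(y)\le C_2\theta^2$ for $|y|\ge L$, so let $|y|\le L$. The function $\phi_k$ is the value at the time $-1$ of a solution of the backward equation with values in $[0,1]$. By Theorem 2.1(i), there is $\varepsilon\in(0,1)$ such that
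$$\phi_k(y)\le\langle\phi_k\rangle_{B_\varepsilon(y)}+C_2\theta^2.$$

Choose $L'$ so that Brownian motion started in $B_{L+1}$ leaves $B_{L'}$ within unit time with probability at most $C_2\theta^2$. Apply the second inequality of Lemma A.1 in $B_{L'}$, to the functional which equals $1$ on paths that exit and $\exp(-|X_{-\theta^2}|/\theta)$ on the others. Averaging over the starting points in $B_\varepsilon(y)$, we find
$$
\phi_k(y)\le3C_2\theta^2+\varepsilon^{-1}e_k^{1/2},
$$
where, in the original variables,
$$e_k=s_k^{-2}\int_{-s_k^2}^{-s_{k+1}^2}\!\int_{B_{L's_k}}|b|^2 .$$
On the region defining $e_k$ we have $K(\kappa|t|,y)\ge cs_k^{-2}$, and these regions are disjoint. Thus (H+) gives $\sum_ke_k\le C$. All indices are therefore good, except for a number bounded in terms of $E$ and $\kappa$. ∎

### 4.2. Estimates for the resource

By Amann's theory [2], (FE) has a unique maximal nonnegative classical solution on an interval $[0,T_{\max})$. If $T_{\max}<\infty$, its $W^{1,p}$ norm is unbounded for $p>2$. The masses of $u$ and $v$ are conserved. The maximum principle bounds $w$ on bounded time intervals, and uniformly in time if $\gamma>0$ or $g=0$.

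Suppose that $w\le W$ on $[0,T_{\max})$. We shall bound the solution by constants that may depend on $W$, the parameters and the data, but not on time. This will prove both assertions of Theorem 2.2.

Each step below uses the previous ones on a time window of bounded length. A parabolic dilation changes only $\mathbb T,\beta,\gamma,g$, and it makes $T_{\max}$ larger than any given number. Since the solution is bounded on compact time intervals, we may assume that all these windows lie in $(1,T_{\max})$. When we apply Proposition 4.1, the drift is multiplied by a cutoff in time, which makes it regular.

Put $f=\beta(u+v)w+\gamma w\ge0$, so that $\|f(t)\|_{L^1(\mathbb T)}\le C$. From any time $t_*$, Duhamel's formula gives
$$
w=w^\flat-h,\qquad h(t)=\int_{t_*}^tS_{d(t-t')}f(t')\,dt',\tag{4.3}
$$
where $w^\flat$ collects the contributions of $w(t_*)$ and $g$. Since $w\ge0$, we have $0\le h\le w^\flat\le C$ for $t\le t_*+3$. Moreover $|\nabla w^\flat|\le C$ for $t_*+1\le t\le t_*+3$.

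**Lemma 4.2.** *The field $\nabla w$ satisfies (H2), and it satisfies (H+) at every point with $\kappa=d$.*

*Proof.* Let $I=[t_1,t_1+s^2]$ with $s\le1$, and take $t_*=t_1-2$. As in [1, Lemma 4.1], we cut the integral defining $h$, here at the time $t_1-s^2$. This gives $h=h^{\rm old}+h^{\rm new}$.

The older part is controlled by the mass. For $t\in I$,
$$
\|\nabla h^{\rm old}(t)\|_{L^4(\mathbb T)}\le C\int_{s^2}^3\tau^{-5/4}\,d\tau\le Cs^{-1/2}.
$$
For the recent part we use $0\le h^{\rm new}\le h\le C$ and the energy identity:
$$
d\iint_{I\times\mathbb T}|\nabla h^{\rm new}|^2\le\int_{t_1-s^2}^{t_1+s^2}\!\!\int_{\mathbb T}fh^{\rm new}\le Cs^2 .
$$
This proves (H2), with $b''=-\nabla h^{\rm new}$.

Next, $(\partial_t-d\Delta)(w^2/2)\le-d|\nabla w|^2+gw$. Integrating against $K(d(t_0-t),x_0-\cdot)$ gives (H+). ∎

In the next two statements we place the origin at an arbitrary point $(t_0,x_0)$. The following lemma is a gradient version of the comparison between two heat kernels, which is familiar from combustion systems [9].

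**Lemma 4.3.** *Let $\mu_\tau$, $0<\tau\le1$, be a measurable family of nonnegative measures on $\mathbb R^2$ such that $\mu_\tau(B_\rho(x))\le\rho^{3/2}\tau^{1/4}$ for all $x$ and all $\rho\le\sqrt\tau$. Then*
$$
\int_0^1\!\!\int|\nabla K(\tau,y)|\,e^{|y|/\sqrt\tau}\,|\nabla w(-\tau,y)|\,d\mu_\tau(y)\,d\tau\le C.
$$

*Proof.* Let $d_1=(1+d)/2$, so that $1<d_1<d$. Then
$$|\nabla K(\tau,y)|\,e^{|y|/\sqrt\tau}\le C\tau^{-3/2}e^{-|y|^2/4d_1\tau}.$$
Use (4.3) with $t_*=-2$. The term $\nabla w^\flat$ contributes at most $C\int_0^1\tau^{-1/2}d\tau$.

For $\nabla h$, consider a source located at $(-T,z)$, and put $\tau'=T-\tau$. It suffices to show that
$$
\int_0^{\min\{T,1\}}J\,d\tau\le CK(dT,z),\tag{4.4}
$$
where
$$
J=\tau^{-3/2}\tau'^{-2}\int|y-z|\exp\Big(-\frac{|y|^2}{4d_1\tau}-\frac{|y-z|^2}{4d\tau'}\Big)\,d\mu_\tau(y).
$$
Indeed, integrating (4.4) against $f(-T,z)$ bounds the contribution of $\nabla h$ by $Ch(0,0)\le C$.

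Let $a=d_1\tau$, $a'=d\tau'$ and $y_*=az/(a+a')$. The exponential in $J$ equals
$$
\exp\Big(-\frac{|z|^2}{4(a+a')}\Big)\exp\Big(-\frac{(a+a')\,|y-y_*|^2}{4aa'}\Big).
$$
The number $aa'/(a+a')$ is comparable to $m=\min\{\tau,\tau'\}$, and $|y-z|\le|y-y_*|+C\tau'|z|/T$. Since $a+a'=dT-(d-d_1)\tau$, the first factor is at most $e^{-|z|^2/4dT}e^{-c|z|^2\tau/T^2}$. Covering the plane by balls of radius $\sqrt m$, we obtain
$$
J\le C\tau^{-5/4}\tau'^{-2}m^{3/4}\Big(m^{1/2}+\frac{\tau'|z|}T\Big)e^{-c|z|^2\tau/T^2}e^{-|z|^2/4dT}.
$$
For $\tau\le T/2$, this gives
$$J\le CT^{-2}\big(1+|z|\tau^{-1/2}e^{-c|z|^2\tau/T^2}\big)e^{-|z|^2/4dT}.$$
For $\tau\ge T/2$, it gives
$$J\le CT^{-5/4}\tau'^{-3/4}e^{-|z|^2/4dT}.$$
In both ranges, the integral in $\tau$ is at most $CT^{-1}e^{-|z|^2/4dT}$. This is (4.4). ∎

### 4.3. From Morrey to $L^\infty$ regularity for the foragers

**Proposition 4.4.** *The density $u$ is bounded.*

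*Proof.* By Lemma 4.2, the estimate (4.1) holds for $u$ at every point. For $0<\tau\le1$ and $0<s\le1$, define
$$
U(\tau)=\int K(\tau,y)\,u(-\tau,y)\,dy,\qquad U^*(\tau)=\sup_{[\tau,1]}U,
$$
$$
V(s)=s^{-2}\int u(-s^2,y)\,e^{-|y|/s}\,dy.
$$
By conservation of mass, these quantities are bounded as long as their argument stays away from $0$.

We first compare $V$ with $U$. Let $\Lambda\ge2$ and $s\le1/\Lambda$. The region $|y|\le\Lambda s$ contributes at most $C_\Lambda U(s^2)$ to $V(s)$. Cover the rest of the plane by balls $B_s(x)$, with $x\in s\mathbb Z^2$ and $|x|>(\Lambda-1)s$. Apply (4.1) between the times $-\Lambda^2s^2$ and $-s^2$. It yields
$$
\int_{B_s(x)}u(-s^2,\cdot)\le C\Lambda^2s^2e^{|x|/(\Lambda s)}\,V(\Lambda s).
$$
Summing over $x$, we get
$$V(s)\le C_\Lambda U(s^2)+C\Lambda^3e^{-\Lambda/2}V(\Lambda s),$$
where $C$ does not depend on $\Lambda$. Fix $\Lambda$ so that the last coefficient is at most $\frac12$. By iteration,
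$$
V(s)\le C\big(1+U^*(s^2)\big).\tag{4.5}
$$

Now let $\tau\le\frac12$ and $\rho\le\sqrt\tau$. Use (4.1) between the times $-2\tau$ and $-\tau$, and then (4.5). We find
$$
\int_{B_\rho(x)}u(-\tau,\cdot)\le C\rho^{3/2}\tau^{1/4}e^{|x|/\sqrt\tau}\big(1+U^*(\tau)\big).
$$
Thus Lemma 4.3 applies to the measures
$$d\mu_\tau=\frac{u(-\tau,y)\,e^{-|y|/\sqrt\tau}\,dy}{C(1+U^*(\tau))},$$
extended by zero for $\tau>\frac12$. The equation for $u$ gives $U'(\tau)=-\chi\int u\,\nabla K\cdot\nabla w\,dy$. Hence
$$
|U'(\tau)|\le A(\tau)\big(1+U^*(\tau)\big),\qquad\int_0^{1/2}A(\tau)\,d\tau\le C.
$$
Grönwall's lemma shows that $U^*\le C$ on $(0,1]$. Letting $\tau\to0$, we obtain $u(0,0)\le C$, and the origin was arbitrary. ∎

### 4.4. The exploiters and global existence

We now go once more around the loop. We use the maximal regularity of the heat equation: the map
$$F\mapsto\nabla\int_{t_*}^tS_{t-t'}\nabla\cdot F(t')\,dt'$$
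is bounded on $L^p$ in space and time, for $1<p<\infty$.

**Lemma 4.5.** *The field $\nabla u$ satisfies (H2), and it satisfies (H+) at every point with $\kappa=1$.*

*Proof.* By Lemma 4.2 and Proposition 4.4, $F=-\chi u\nabla w$ satisfies (H2). Let $I=[t_1,t_1+s^2]$ and $t_*=t_1-2$, and write
$$u(t)=S_{t-t_*}u(t_*)+\int_{t_*}^tS_{t-t'}\nabla\cdot F\,dt'.$$
The first term has a bounded gradient on $I$. Cut the integral at the time $t_1-s^2$. The recent part has the required decomposition, by maximal regularity in $L^4$ and in $L^2$.

Split the older part into the windows $R^2\le t_1-t'\le4R^2$, with $R=2^js$. On each window write $F=F'+F''$ as in (H2), and use
$$
\|\nabla S_\tau\nabla\cdot F\|_4\le C\tau^{-1}\|F'\|_4+C\tau^{-5/4}\|F''\|_2 .
$$
For $t\in I$, the window contributes at most $CR^{-1/2}$ to the $L^4(\mathbb T)$ norm of the gradient. The sum over the windows is at most $Cs^{-1/2}$, which proves (H2).

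For (H+), we integrate the identity
$$
(\partial_t-\Delta)\frac{u^2}2=-|\nabla u|^2-\chi\nabla\cdot(u^2\nabla w)+\chi u\nabla u\cdot\nabla w
$$
against $K(t_0-t,x_0-\cdot)$ over $t_0-1<t<t_0$. Since $u$ is bounded, Young's inequality gives
$$
\iint K|\nabla u|^2\le C+C\iint|\nabla K||\nabla w|+C\iint K|\nabla w|^2 .
$$
The first integral on the right is bounded by Lemma 4.3, with $\mu_\tau$ a multiple of the Lebesgue measure. The second is bounded by Lemma 4.2, because $K(\tau,\cdot)\le d\,K(d\tau,\cdot)$. ∎

*Proof of Theorem 2.2.* In the time variable $Dt$, the density $v$ solves the equation of Proposition 4.1 with the drift $\xi\nabla u/D$. The conclusions of Lemma 4.5 survive this change of time, with other constants and $\kappa=1/D$. Taking $s=1$ in (4.1), we get
$$\int_{B_\rho(x)}v(t,\cdot)\le C\rho^{3/2},\qquad \rho\le1.$$
The same bound then holds for $f$, and (4.3) yields
$$
|\nabla w|\le C+C\int_0^2\tau^{-3/2}\tau^{3/4}\,d\tau\le C.
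$$
Thus $u\nabla w$ is bounded. By maximal regularity, $\nabla u$ is bounded in $L^p((t-1,t)\times\mathbb T)$ for every $p<\infty$, uniformly in $t$.

The loop now closes with a sublinear power, as in [1]. Let $Y(t)=\sup_{t'\le t}\|v(t')\|_\infty$. Conservation of mass gives $\|v\|_{12}\le CY^{11/12}$. By Duhamel's formula,
$$
\|v(t)\|_\infty\le C+C\int_0^1\tau^{-2/3}\|(v\nabla u)(t-\tau)\|_6\,d\tau\le C+CY(t)^{11/12}.
$$
In the last step we used Hölder's inequality and $\tau^{-2/3}\in L^{12/11}(0,1)$. Therefore $v$ is bounded.

Finally, $f$ is bounded, so the parabolic $L^p$ theory [8] bounds $w$, then $u$, then $v$ in $W^{2,1}_p$ on unit time windows, for every $p<\infty$. In particular their gradients are bounded. The extension criterion gives $T_{\max}=\infty$. If $\gamma>0$ or $g=0$, then $W$ is independent of time, and so are all the bounds above. ∎

## Appendix A. A useful entropy inequality

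**Lemma A.1.** *Let $b$ be regular, $O$ a ball, $y\in O$ and $s<s_1$. Let $\mathbb P$ and $\mathbb P^0$ be the laws of the paths started at $(s,y)$, with and without drift, and stopped when they leave $O$ or at the time $s_1$. Set*
$$
\Pi=\int_s^{s_1}\!\!\int_OK(s'-s,y-z)\,|b(s',z)|^2\,dz\,ds'.
$$
*Then, for every event $A$ and every functional $F$ with values in $[0,1]$,*
$$
\mathbb P^0(A)\log\frac1{\mathbb P(A)}\le\frac\Pi4+\log2,\qquad |\mathbb EF-\mathbb E^0F|\le\Pi^{1/2}.
$$

*Proof.* By Girsanov's theorem, the relative entropy of $\mathbb P^0$ with respect to $\mathbb P$ is
$$H=\frac14\,\mathbb E^0\!\int|b(s',X_{s'})|^2\,ds'\le\frac\Pi4,$$
the integral being taken up to the stopping time. Relative entropy decreases when the measures are restricted to the partition $\{A,A^c\}$. With $p=\mathbb P^0(A)$ and $p'=\mathbb P(A)$, this gives
$$
H\ge p\log\frac p{p'}+(1-p)\log\frac{1-p}{1-p'}\ge p\log\frac1{p'}-\log2 .
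$$
The second assertion follows from Pinsker's inequality $|\mathbb EF-\mathbb E^0F|\le(H/2)^{1/2}$. ∎
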